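# Polynomial-Size Hitting Sets for Any-Order Read-Once Oblivious Branching Programs, and Known-Order Hitting Sets in Every Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gurjar, Korwar and Saxena constructed hitting sets for two classes of read-once oblivious arithmetic branching programs (ROABPs) with $n$ variables, individual degree $d$ and width $w$. We improve both constructions.

For a known variable order, their hitting set has size $O(ndw^{\log n})$ and needs characteristic zero or large characteristic. We obtain the same size in every characteristic.

For polynomials computed by width-$w$ ROABPs in any order, their hitting set has size $(ndw)^{O(\log\log w)}$. Our main result is a hitting set of size $\mathrm{poly}(n,d,w)$, over every field and for all values of the parameters. In particular, commutative ROABPs and sums of products of univariate polynomials have deterministic polynomial-time blackbox identity tests.

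## 1 Introduction

Polynomial identity testing (PIT) is the problem of deciding whether a succinctly described polynomial is zero. A blackbox test may only evaluate the polynomial. Designing a deterministic one amounts to constructing a *hitting set*: a set of points that contains a non-root of every nonzero polynomial in the class.

An ROABP computes an entry of a product of $w\times w$ matrices in which each matrix depends on its own single variable. Nisan [Nis91] characterized the width by the ranks of coefficient matrices, and Raz and Shpilka [RS05] gave a polynomial-time whitebox test. Hitting sets of size $(ndw)^{O(\log n)}$ are due to Forbes and Shpilka [FS13] for a known order, and to Agrawal et al. [AGKS15] for an unknown order. Guo and Gurjar [GG20] improved these bounds for small width.

Gurjar, Korwar and Saxena [GKS17] obtained size $O(ndw^{\log n})$ for a known order, when the characteristic is zero or large. They asked for a construction over all fields. Our first result provides one.

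**Theorem (Theorem 3.2).** *In every characteristic, width-$w$ ROABPs of individual degree $d$ in a known order have an explicit hitting set of size $d(2w)^{\lceil\log n\rceil}+1$.*

Our main result concerns *any-order* ROABPs, that is, polynomials that have width at most $w$ in every variable order. The class contains commutative ROABPs, sums of products of univariates, and sums of powers of linear forms.

Forbes, Saptharishi and Shpilka [FSS14] gave hitting sets of size $d^{O(\log w)}(nw)^{O(\log\log w)}$ for this class, and [GKS17] improved this to $(ndw)^{O(\log\log w)}$. Guo and Gurjar [GG20] reached polynomial size for width up to $2^{O(\log(nd)/\log\log(nd))}$, in zero or large characteristic. For general width, the best bound we know of is $\mathrm{poly}(n,d,w^{\log\log w})$; see [KST26] for its recent use.

Recently, Bhardwaj et al. [BLM+26] obtained polynomial size in characteristic zero for polynomials with few linearly independent partial derivatives. These form a subclass, which does not even contain $x_1x_2\cdots x_n$ with polynomial parameters. Polynomial-size *matrix* hitting points for noncommutative models are also known [OAI26, BLM+26], but they do not give scalar points for ROABPs. We settle the whole any-order class.

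**Theorem (Theorem 4.7).** *Over every field, the $n$-variate polynomials of individual degree $d$ computed by width-$w$ ROABPs in any order have a hitting set of size $\mathrm{poly}(n,d,w)$, constructible with $\mathrm{poly}(n,d,w)$ field operations.*

This is optimal up to the constant in the exponent. Indeed, the class contains the linear space of all sums of univariates when $w\ge2$, and the span of any $w$ monomials of individual degree at most $d$.

We keep the two-step plan of [FSS14, GKS17]. First, shift the polynomial so that it has a monomial in $O(\log w)$ variables; this is the rank concentration of Agrawal, Saha and Saxena [ASS13]. Second, hash down to that many variables and hit the result. In [GKS17] both steps are recursive and cost a polynomial factor at each of $\log\log w$ levels. We perform both steps with the substitution
$$x_j\mapsto g(s^{m-j}z),\qquad j=1,\dots,m,$$
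where $g$ is a $q$-exponential series. Each variable acts at its own scale, and each scale costs only a constant factor. So $m=O(\log w)$ scales cost a polynomial.

The idea of truncating transcendental series, and of bounding orders of vanishing by a Wronskian, comes to us from [BLM+26]. That paper also records Mrinal Kumar's observation that exponentials with geometrically spaced frequencies hit sparse polynomials, and asks whether this extends to other classes. Our substitution is a $q$-analogue of his. Our zero estimate (Lemma 4.1) is of a classical kind in transcendence theory, and uses the folded Wronskian (see [GK16]). The new ingredients are the two inductions over scales, Lemmas 4.2 and 4.5.

## 2 Preliminaries

### 2.1 Definitions and notation

Logarithms are to base 2, and $n,d,w\ge1$. The *support* of a monomial is the set of variables that occur in it. For a vector space $P$, we write $P[x]$ for the polynomials in $x$ with coefficients in $P$, and $P[x]_{<L}$ for those of degree less than $L$.

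Let $B\subseteq K[x_1,\dots,x_m]$ be a subspace and let $S\subseteq[m]$. Expand the elements of $B$ as polynomials in the variables outside $S$. The span of all the resulting coefficients is denoted $B_S\subseteq K[x_i:i\in S]$. The *cut rank* of a polynomial $f$ at $S$ is $\dim\langle f\rangle_S$. It is the rank of a coefficient matrix, so it is unchanged by field extensions.

The *order* of a power series is the least total degree of a monomial in it, and $\operatorname{ord}0=\infty$.

As usual, if $\mathbb F$ is too small, the hitting set may lie in an extension whose size is polynomial in that of the hitting set. This cannot be avoided: over $\mathbb F_2$, the indicator of any point of $\mathbb F_2^n$ has width one. From now on we assume that $\mathbb F$ is large enough.

### 2.2 Arithmetic branching programs

A width-$w$ ROABP in the order $\pi$ is an expression
$$f=\mathbf u^{\mathsf T}D_1(x_{\pi(1)})\cdots D_n(x_{\pi(n)})\,\mathbf v,$$
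where $\mathbf u,\mathbf v\in\mathbb F^w$ and each $D_i$ is a $w\times w$ matrix of univariate polynomials. Splitting the product shows that the cut rank at every prefix of the order is at most $w$ [Nis91]. Hence a polynomial computed by width-$w$ ROABPs in any order has *all* its cut ranks at most $w$. This is the only property of the class that we use.

## 3 Hitting set for known-order ROABP

### 3.1 Bivariate ROABP

Fix $q\in\mathbb F^*$ and put
$$\alpha(t)=\sum_{c=0}^{w-1}\frac1{t-q^c},\qquad \beta(t)=\sum_{c=0}^{w-1}\frac{q^c}{t-q^c}.$$
The next lemma combines the top-diagonal argument of [GKS17] with evaluation along a geometric progression, as in [FS12].

**Lemma 3.1.** *Let $f=\sum_{r=1}^w u_r(x_1)v_r(x_2)$ be nonzero, of individual degree at most $d$. If $q$ has multiplicative order greater than $\max(d,w)$, then $f(\alpha(t),\beta(t))\ne0$.*

*Proof.* Let $f_m$ be the top homogeneous part of $f$, of degree $m$. The coefficient matrix of $f$ has rank at most $w$. Its rows that contain a nonzero coefficient of $f_m$ end in distinct columns, so they are independent. Thus $f_m$ has at most $w$ monomials.

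The elements $q^0,\dots,q^d$ are distinct. By the Vandermonde determinant, $f_m(1,q^c)\neq0$ for some $0\le c<w$. This value is the coefficient of $(t-q^c)^{-m}$ in the Laurent expansion of $f(\alpha,\beta)$ at $q^c$. ∎

### 3.2 $n$-variate ROABP

**Theorem 3.2.** *Let $n\geq2$ and $D=d(2w)^{\lceil\log n\rceil}$. In every characteristic, one can construct with $\mathrm{poly}(D)$ field operations a hitting set of size $D+1$ for width-$w$ ROABPs of individual degree $d$ in a known order.*

*Proof.* We use the halving recursion of [GKS17]. Pad $n$ to a power of two, and number the variables in the given order. Find $q$ of order greater than $D$ by testing at most $D^2+2$ field elements.

Replace $(x_{2i-1},x_{2i})$ by $(\alpha(t_i),\beta(t_i))$, one pair at a time. Lemma 3.1, applied over the field generated by the other variables, shows that the polynomial stays nonzero. Multiply the merged layer by $\prod_c(t_i-q^c)^{2d}$. The result is a width-$w$ ROABP in $n/2$ variables, of individual degree at most $2wd$.

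After $\log n$ rounds we have a nonzero polynomial $F(t)$ of degree at most $D$. At most $\sum_{j<\log n}2^jw^{j+1}\le D$ values of $t$ meet a pole in some round. At any other value, $F(t)\ne0$ implies that $f$ is nonzero at the corresponding point. Any $D+1$ such values give a hitting set. ∎

## 4 Any-order ROABP

Throughout this section, $K$ is a field and $q\in K^*$ is not a root of unity. Define
$$g(z)=\sum_{i\ge0}\frac{z^i}{(q-1)(q^2-1)\cdots(q^i-1)},\qquad\text{so that}\quad g(qz)=(1+z)\,g(z).$$

We use one elementary fact repeatedly. If $\Phi\in K[[s,z]]$, then the coefficient of $s^\tau$ in $\Phi(s,sz)$ is the degree-$\tau$ part of $\Phi$ evaluated at $s=1$. Therefore:

$(\ast)$ The $s$-adic order of $\Phi(s,sz)$ equals $\operatorname{ord}\Phi$, and its coefficient of $s^\tau$ is a polynomial in $z$ of degree at most $\tau$.

### 4.1 A zero estimate

**Lemma 4.1.** *Let $P\subseteq K[z]$ be a $u$-dimensional space of polynomials of degree at most $\tau$. Let $Z\subseteq P[x]_{<L}$ be a subspace such that $h|_{x=g(z)}$ has order at least $t$ for every $h\in Z$. Then*
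$$t\,\dim Z\le uL\,(\tau+uL^2).$$

*Proof.* The series $g$ is transcendental over $K(z)$. Otherwise, let its minimal polynomial have degree $k\geq1$ and constant term $r(z)\ne0$. Substituting $qz$ for $z$ gives $r(qz)=(1+z)^kr(z)$, which is impossible by comparing degrees.

Hence $V=\sum_{j<L}Pg^j$ has dimension $uL$, and $Z$ embeds in $V$. For a basis $(\varphi_a)$ of $V$, consider
$$\Omega(z)=\det\big(\varphi_a(q^lz)\big)_{a,\ 0\le l<uL}.$$
A change of basis multiplies $\Omega$ by a nonzero constant.

First take a basis with distinct orders $e_a$. The Vandermonde determinant $\det(q^{le_a})$ is nonzero, so $\operatorname{ord}\Omega=\sum_a e_a\ge t\dim Z$.

Next take a basis of elements $pg^j$ with $p\in P$. Since $g(q^lz)=g(z)\prod_{i<l}(1+q^iz)$, the series $\Omega$ is a power of the unit $g$ times a polynomial of degree at most $uL(\tau+uL\cdot L)$. This bounds $\operatorname{ord}\Omega$. ∎

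### 4.2 Polynomials in few variables

For $h\in K[x_1,\dots,x_m]$ define
$$\phi_m(h)=h\big(g(s^{m-1}z),\dots,g(sz),g(z)\big),\qquad \nu_m(h)=\operatorname{ord}\phi_m(h).$$
If $h=\sum_e p_e\,x_m^e$, then
$$\phi_m(h)=\sum_e \phi_{m-1}(p_e)(s,sz)\;g(z)^e.\tag{1}$$

For a subspace $B\subseteq K[x_1,\dots,x_m]$, put $\Gamma(B)=\sum_{S\subseteq[m]}\dim B_S$. This is at least $\dim B$, and it does not increase on passing to a subspace. We show that if every element of $B$ vanishes to high order, then $\Gamma(B)$ is large.

**Lemma 4.2.** *Fix $G\ge1$ and put $R=4Gd^2$. Let $B\neq0$ be a space of polynomials in $m$ variables, of individual degree at most $d$, with $\Gamma(B)\le G$. Suppose that $\theta>0$ and that $\nu_m(h)+R\ge\theta$ for all $h\in B$. Then*
$$\dim B\cdot\sqrt\theta\;\le\;8^m\sqrt R\;\Gamma(B)^2 .$$

*Proof.* We induct on $m$. For $m=0$ we have $B=K$, $\Gamma(B)=1$ and $\theta\le R$.

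Let $m\ge1$. Write $x=x_m$, $b=\dim B$, $\Gamma=\Gamma(B)$ and $C=8^{m-1}\sqrt R$. Suppose for a contradiction that
$$b\sqrt\theta>8C\,\Gamma^2.\tag{2}$$

*Coefficient spaces.* Let $U=B_{[m-1]}$. Let $U_e\subseteq U$ consist of the coefficients of $x^e$ in those elements of $B$ that have $x$-degree at most $e$. Put $b_e=\dim U_e$, so that $\sum_e b_e=b$.

Let $S\subseteq[m-1]$. Then $B_S=U_S$. Also, the coefficients of $x^e$ in the elements of $B_{S\cup\{m\}}$ of $x$-degree at most $e$ include all of $(U_e)_S$. So $\dim B_{S\cup\{m\}}\ge\sum_e\dim(U_e)_S$. Summing over $S$ gives
$$\Gamma\ge\Gamma(U),\qquad \Gamma\ge\sum_e\Gamma(U_e).\tag{3}$$
In particular, the induction hypothesis applies to all subspaces of $U$, and $\dim U\le G$.

*Weights on $U$.* Call $\nu_{m-1}(p)+R$ the *weight* of $p\in U$. Take a basis of $U$ adapted to the filtration by weight, with weights $\theta_1\ge\theta_2\ge\cdots$. Apply the induction hypothesis to the span of its first $i$ elements. It shows that $\theta_i$ is finite and that $\theta_i\le C^2\Gamma^4/i^2$. Hence, for every $\lambda>0$,
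$$\sum_{i:\ \theta_i\le\lambda}\theta_i\le\int_0^\infty\min\Big(\lambda,\frac{C^2\Gamma^4}{y^2}\Big)\,dy=2C\,\Gamma^2\sqrt\lambda.\tag{4}$$

*Half of each $U_e$ has large weight.* Fix $e$ with $b_e>0$, and put
$$\lambda=\theta\,(b_e/2b)^2\le\theta/4 .$$
Let $U'\subseteq U$ be the subspace of elements of weight greater than $\lambda$. Let $r$ be the codimension of $U_e\cap U'$ in $U_e$. We claim that $r<b_e/2$.

Choose $h_1,\dots,h_r\in B$ of $x$-degree $e$ whose leading coefficients are independent modulo $U'$. Let
$$Z=\operatorname{span}\{x^ih_a: 0\le i<d,\ 1\le a\le r\}\subseteq U[x]_{<2d}.$$
Comparing leading coefficients shows that $\dim Z=rd$ and $Z\cap U'[x]=0$. Every $h\in Z$ satisfies $\nu_m(h)\ge\theta-R$.

For an integer $\tau\geq0$, let $U^\tau=\{p\in U:\nu_{m-1}(p)\ge\tau\}$. Map $p\in U^\tau$ to the coefficient of $s^\tau$ in $\phi_{m-1}(p)(s,sz)$. By $(\ast)$, this map has kernel $U^{\tau+1}$, and its image $P_\tau$ consists of polynomials of degree at most $\tau$. The dimension $u_\tau$ of $P_\tau$ is the number of $i$ with $\theta_i=\tau+R$.

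Let $Z_\tau\subseteq P_\tau[x]_{<2d}$ be the image of $Z\cap U^\tau[x]$ under this map. Since $Z\cap U'[x]=0$,
$$\sum_{\tau+R\le\lambda}\dim Z_\tau=rd .$$
By (1), substituting $x=g(z)$ in an element of $Z_\tau$ gives the coefficient of $s^\tau$ in $\phi_m(h)$, for some $h\in Z$. When $\tau+R\le\lambda$, this coefficient has order at least $\theta-R-\tau\ge\theta/2$. Lemma 4.1 with $L=2d$ now gives
$$\tfrac\theta2\dim Z_\tau\le2d\,u_\tau(\tau+4u_\tau d^2)\le 2d\,u_\tau(\tau+R).$$
Sum over $\tau$, and use (4) and then (2):
$$r\le\frac{8C\Gamma^2\sqrt\lambda}{\theta}=\frac{8C\Gamma^2}{b\sqrt\theta}\cdot\frac{b_e}2<\frac{b_e}2 .$$
This proves the claim.

*Conclusion.* Apply the induction hypothesis to $U_e\cap U'$, with $\lambda$ in place of $\theta$. It gives $(b_e/2)\sqrt\lambda\le C\,\Gamma(U_e)^2$, that is,
$$\Gamma(U_e)\ge b_e\left(\frac{\sqrt\theta}{4Cb}\right)^{1/2}.$$
Summing over $e$ and using (3), we get $\Gamma^2\ge b\sqrt\theta/(4C)$. This contradicts (2). ∎

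**Corollary 4.3.** *Let $f\in K[x_1,\dots,x_m]$ be nonzero, with individual degree at most $d$ and all cut ranks at most $w$. Then $\nu_m(f)<2^{11m+2}w^5d^2$.*

*Proof.* Apply Lemma 4.2 with $B=\langle f\rangle$ and $G=2^mw$. It gives $\nu_m(f)+R\le64^mRG^4$. ∎

### 4.3 Rank concentration

We next show that, at the same point, no nonzero element of a given $w$-dimensional space vanishes on all of $O(\log w)$ axis-parallel hyperplanes. We need two facts of linear algebra.

The first is the existence of *minimal bases* [For75]. Every $c$-dimensional subspace of $K(z)^k$ is spanned by the columns of a $k\times c$ matrix $Q$ over $K[z]$ with two properties. Its $c\times c$ minors have greatest common divisor 1, and their largest degree equals the sum of the degrees of the columns.

The second is an exchange property.

**Lemma 4.4.** *Suppose that a matrix over a discrete valuation ring has an $r\times r$ minor of finite valuation $h$, and a minor of finite valuation $h'$ with column set $J$. Then it has a minor of size at least $r$ and valuation at most $h+h'$ whose columns include $J$.*

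*Proof.* Invertible row operations preserve the least valuation of the minors with a given column set. So we may assume that the columns in $J$ vanish outside the first $|J|$ rows. In those rows they have a determinant of valuation at most $h'$.

Take an $r\times r$ minor of valuation at most $h$, and expand it along those of its rows that are among the first $|J|$. This yields a minor in the remaining rows, of size at least $r-|J|$ and valuation at most $h$. Its columns avoid $J$. The two minors together form the required block triangular minor. ∎

For a matrix $M$ over $K[[s,z]]$ and a number $T>0$, define the *defect*
$$\delta_T(M)=\min_\Delta\Big(\#\{\text{columns of }M\text{ not used by }\Delta\}+\frac{\operatorname{ord}\Delta}{T}\Big).$$
Here $\Delta$ ranges over all square minors, including the empty minor $1$. The defect is invariant under changes of basis over $K$. The defect of a block triangular matrix is at most the sum of the defects of its diagonal blocks. If $\delta_T(M)<1$, then some minor uses all the columns and has order less than $T$.

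Let $Y$ be a finite-dimensional $K$-space, and let $W\subseteq Y[x_1,\dots,x_j]$ be a finite-dimensional subspace. Let $M_j(W)$ be the matrix of the map
$$p\longmapsto\big(p|_{x_i=g(s^{j-i}z)}\big)_{i=1,\dots,j}.$$
In the $i$-th component, only $x_i$ is substituted. The columns correspond to a basis of $W$. The rows correspond to a choice of $i$, a coordinate of $Y$, and a monomial in the other variables.

**Lemma 4.5.** *If $W$ has individual degree at most $d$ and $\dim W\le w$, then*
$$\delta_{T_j}(M_j(W))\le(31/32)^j(\dim W)^2,\qquad\text{where } T_j=256^jw^3d^2 .$$

*Proof.* We induct on $j$, for all $Y$ and $W$ at once. For $j=0$ the empty minor suffices.

Let $j\ge1$. Put $x=x_j$, $T=T_{j-1}$, $T'=T_j$ and $\gamma=(31/32)^{j-1}(\dim W)^2$. Absorbing $x$ into the coefficient space $Y$ defines the matrix $M=M_{j-1}(W)$. Then
$$M_j(W)=\begin{pmatrix}M(s,sz)\\ A(g(z))\end{pmatrix},$$
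where the columns of $A(x)$ are the basis elements of $W$, expanded in the variables other than $x$. The entries of $A$ have degree at most $d$.

*Step 1: the part of $W$ on which $A$ has low rank.* For a subspace $V\subseteq W$, let $\rho(V)$ be the rank over $K(x)$ of $A$ restricted to $V$. Choose $W'\subseteq W$ to maximize $\dim W'-4\rho(W')$. Then
$$\rho(W')\le\tfrac14\dim W',\qquad \rho(V)-\rho(W')\ge\tfrac14\dim(V/W')\quad\text{whenever }W'\subseteq V\subseteq W.\tag{5}$$
Use a basis of $W$ that extends one of $W'$.

Let $U_e$ be the space of coefficients of $x^e$ in the elements of $W'$ of $x$-degree at most $e$. Elements with independent leading coefficients are independent over $K(x)$, so $\dim U_e\le\rho(W')$. In a basis adapted to the $x$-degree, $M_{j-1}(W')$ is block triangular with diagonal blocks $M_{j-1}(U_e)$. Moreover,
$$\sum_e(\dim U_e)^2\le\rho(W')\dim W'\le\tfrac14(\dim W)^2 .$$
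So the induction hypothesis gives
$$\delta_T(M_{j-1}(W'))\le\gamma/4,\qquad \delta_T(M)\le\gamma .$$

Apply Lemma 4.4 to the minors attaining these two defects, in the matrix $M(s,sz)$ over the ring $K(z)[[s]]$. By $(\ast)$, we obtain a minor $\Delta$ of $M$, of some order $H$, that omits $c_1$ columns in $W'$ and $c_2$ other columns, where
$$c_1\le\gamma/4,\qquad c_1+c_2\le\gamma,\qquad H\le\tfrac54\gamma T.\tag{6}$$
We will enlarge $\Delta$ by rows from $A$, so as to recover about a sixteenth of the $c_2$ omitted columns.

*Step 2: new rows.* Fix a nonzero minor of $A$ of size $\rho(W')$ within the columns of $W'$. Border it by any further row and a variable column. This gives a $K[x]$-combination of rows of $A$ that vanishes on $W'$. Write all these combinations as $(0\ \ A'(x))$, where $A'$ has $k=\dim(W/W')$ columns. The entries of $A'$ have degree at most $(\rho(W')+1)d\le wd$. On a subspace $V/W'$, the matrix $A'$ has rank $\rho(V)-\rho(W')$.

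We claim that
$$A'(g(z))\,v(z)\not\equiv0\pmod{z^{T'}}\quad\text{for every nonzero }v\in K[z]^k\text{ of degree less than }T'/16.\tag{7}$$

Let the coefficients of $v$ span a space $V/W'$ of dimension $u\le w$. In a basis of that space, the coordinates of $v$ are $u$ independent polynomials. Let $P$ be their span. By (5), at least $u/4$ entries of $A'(x)v(z)$ are independent over $K(x)$, as elements of $P\otimes K(x)$. Their multiples by $1,x,\dots,x^{wd-1}$ span a space $Z\subseteq P[x]_{<2wd}$ of dimension at least $uwd/4$.

If (7) fails for $v$, then Lemma 4.1 gives
$$T'\cdot\frac{uwd}4\le2uwd\Big(\frac{T'}{16}+4uw^2d^2\Big).$$
Hence $T'\le64w^3d^2$, which is false. This proves (7).

*Step 3: bordering $\Delta$.* Let $M'$ be the submatrix of $M(s,sz)$ formed by the rows of $\Delta$, the columns of $\Delta$ in $W'$, and all $k$ columns outside $W'$. It has $c_2$ more columns than rows. For a $c_2\times k$ matrix $E$ over $K[[z]]$, Laplace expansion gives
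$$\Delta_E:=\det\begin{pmatrix}M'\\ 0\ \ E\end{pmatrix}=\sum_{J\subseteq[k],\ |J|=c_2}\pi_J\det E_J .$$
Here $\pi_J$ is the signed maximal minor of $M'$ that omits the columns $J$. One of the $\pi_J$ is $\pm\Delta(s,sz)$. The $\pi_J$ are Plücker coordinates of the projection of $\ker M'$ to the last $k$ coordinates.

Let $H_0\le H$ be the least $s$-adic order of the $\pi_J$, and let $\bar\pi_J$ be the coefficient of $s^{H_0}$ in $\pi_J$. By $(\ast)$, the $\bar\pi_J$ are polynomials in $z$ of degree at most $H$. They satisfy the Plücker relations, because those relations are homogeneous. So they are the coordinates of a $c_2$-dimensional subspace of $K(z)^k$.

Let $Q$ be a minimal basis of this subspace, with column degrees $\kappa_1,\dots,\kappa_{c_2}$, and let $Q_J$ denote its rows indexed by $J$. Then $\bar\pi_J=\psi\det Q_J$ for some nonzero $\psi\in K[z]$, and
$$\deg\psi+\sum_a\kappa_a\le H .$$
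By the Cauchy–Binet formula, the coefficient of $s^{H_0}$ in $\Delta_E$ is $\psi\det(EQ)$. Therefore
$$\operatorname{ord}\Delta_E\le2H+\operatorname{ord}\det(EQ).\tag{8}$$

*Step 4: choosing $E$.* Consider the vectors $y\in K[z]^{c_2}$ with $\deg y_a<T'/16-\kappa_a$ for all $a$. They form a space of dimension at least $c_2T'/16-H$. By (7), the map $y\mapsto A'(g)Qy\bmod z^{T'}$ is injective on this space.

Suppose that the Smith form of $A'(g)Q$ over $K[[z]]$ has $r$ diagonal entries of order less than $T'$, and that these orders sum to $\eta$. The image of this matrix modulo $z^{T'}$ then has dimension $rT'-\eta$. Hence
$$rT'-\eta\ge c_2T'/16-H.\tag{9}$$

Some $r\times r$ minor of $A'(g)Q$ has order $\eta$. Since $Q(0)$ has full column rank, the rows of $Q$ generate $K[[z]]^{c_2}$. So the $r$ rows of this minor can be completed by $c_2-r$ rows of $Q$ to a square matrix whose determinant has order at most $\eta$. In other words, some $E$ consisting of $r$ rows of $A'(g)$ and $c_2-r$ unit vectors satisfies $\operatorname{ord}\det(EQ)\le\eta$.

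For this $E$, expand $\Delta_E$ along the unit rows. The result is a $K[[z]]$-combination of minors of $M_j(W)$, each omitting $c_1+c_2-r$ columns. One of them has order at most $\operatorname{ord}\Delta_E$. By (8), (9) and (6),
$$\delta_{T'}(M_j(W))\le c_1+c_2-r+\frac{2H+\eta}{T'}\le\frac{15}{16}(c_1+c_2)+\frac{c_1}{16}+\frac{3H}{T'}\le\Big(\frac{60}{64}+\frac1{64}+\frac1{64}\Big)\gamma .$$
The right side is $\frac{31}{32}\gamma$, as required. ∎

### 4.4 The hitting set

Let $K=\mathbb F(q)$, where $q$ is an indeterminate. Put
$$\ell=44\lceil\log 2w\rceil .$$
Since $(31/32)^{22}<1/2$, we have $(31/32)^\ell w^2<1$. By adding dummy variables we may assume $n\ge\ell$. Put
$$N=2^{11\ell+4}w^5n^6d^4=\mathrm{poly}(n,d,w).$$
Let $g_N$ be the truncation of $g$ modulo $z^N$, and let
$$a_j(s,z)=g_N(s^{\ell-j}z),\qquad j\in[\ell].$$
Replacing $g$ by $g_N$ changes no term of total degree less than $N$ in the series of Corollary 4.3, or in the minors of Lemma 4.5.

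Naor, Schulman and Srinivasan [NSS95] construct, in time $2^{O(\ell)}\mathrm{poly}(n)$, a family $\mathcal P$ of $2^{O(\ell)}\log n$ maps $[n]\to[\ell]$ such that every $\ell$-subset is mapped bijectively by some member. Choose distinct nodes $v_\sigma\in\mathbb F$ for $\sigma\in\mathcal P$, with Lagrange polynomials $L_\sigma(v)$. Define the shift $\mathbf b$ by
$$b_i=\sum_{\sigma\in\mathcal P}L_\sigma(v)\,a_{\sigma(i)}(s,z).$$
Its entries lie in the field $K'=K(s,z,v)$.

**Lemma 4.6.** *Let $f\in\mathbb F[x_1,\dots,x_n]$ be nonzero, with individual degree at most $d$ and all cut ranks at most $w$. Then $f(\mathbf b+\mathbf x)$ has a monomial whose support has size less than $\ell$.*

*Proof.* Let $S\subseteq[n]$ have size $\ell$, and put $W=\langle f\rangle_S\otimes K$. We first show that the map $p\mapsto(p|_{x_i=b_i})_{i\in S}$ is injective on $W\otimes K'$.

Choose $\sigma\in\mathcal P$ that is bijective on $S$, and number the variables in $S$ by $\sigma$. At $v=v_\sigma$, the matrix of the map is $M_\ell(W)$ with $g_N$ in place of $g$. By Lemma 4.5, $M_\ell(W)$ has a minor that uses all the columns and has order less than $T_\ell\le N$. This minor stays nonzero after truncation. So the matrix has full column rank over $K'$.

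Now take a monomial of $f(\mathbf b+\mathbf x)$ with smallest support, and suppose that this support contains a set $S$ of size $\ell$. Let $\mu$ be the part of the monomial outside $S$. Shift only the variables outside $S$ by $\mathbf b$, and let $p$ be the coefficient of $\mu$ in the result. Then $p$ is a nonzero element of $W\otimes K'$.

By minimality of the support, every monomial of $p(\mathbf b_S+\mathbf x_S)$ contains all the variables of $S$. Thus $p|_{x_i=b_i}=0$ for every $i\in S$. This contradicts injectivity. ∎

**Theorem 4.7.** *Over every field $\mathbb F$, one can construct with $\mathrm{poly}(n,d,w)$ field operations a hitting set of size $\mathrm{poly}(n,d,w)$ for the $n$-variate polynomials of individual degree at most $d$ that are computed by width-$w$ ROABPs in any order.*

*Proof.* Let $f$ be a nonzero polynomial in the class. By Lemma 4.6, there is a set $S$ of size $\ell$ such that $f(\mathbf b+\mathbf x)$ stays nonzero when the variables outside $S$ are set to zero. Choose $\sigma\in\mathcal P$ that is bijective on $S$.

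As in [FSS14], we use a hashed form of the Shpilka–Volkovich map [SV15]. Let $\lambda_1,\dots,\lambda_n$ be the Lagrange polynomials for distinct nodes $\xi_1,\dots,\xi_n\in\mathbb F$. Substitute
$$x_i\mapsto b_i+\lambda_i(y_{\sigma(i)})\,y'_{\sigma(i)}$$
in $f$. The result is nonzero, because setting $y_{\sigma(i)}=\xi_i$ for $i\in S$ recovers the restriction above. Its degree in each $y_j$ is less than $n^2d$. So it stays nonzero under $y'_j=y_j^{n^2d}$. We obtain a nonzero polynomial $F\in K'[y_1,\dots,y_\ell]$ of individual degree at most $2n^3d^2$.

Each $x_i$ has been replaced by a polynomial in the single variable $y_{\sigma(i)}$. Hence the cut rank of $F$ at a set $J\subseteq[\ell]$ is at most the cut rank of $f$ at $\sigma^{-1}(J)$, which is at most $w$. Apply Corollary 4.3 over $K'$, with new variables $s',z'$. It gives $\nu_\ell(F)<N$, and so
$$F\big(a_1(s',z'),\dots,a_\ell(s',z')\big)\ne0 .$$

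We have shown that $f\circ\mathcal G_\sigma\ne0$ for some $\sigma\in\mathcal P$, where
$$(\mathcal G_\sigma)_i=b_i+\lambda_i(y)\,y^{n^2d}\Big|_{y=a_{\sigma(i)}(s',z')} .$$
The maps $\mathcal G_\sigma$ do not depend on $f$. They are rational maps in the six variables $q,s,z,v,s',z'$. Their denominators are powers of $\Theta(q)=\prod_{i=1}^{N-1}(q^i-1)$, and all their degrees are $\mathrm{poly}(n,d,w)$.

Put $e=nd(n+n^2d)+1$. Then $\Theta^e\cdot(f\circ\mathcal G_\sigma)$ is a nonzero polynomial divisible by $\Theta$, and its degree is at most some computable $D=\mathrm{poly}(n,d,w)$. Fix $\Lambda\subseteq\mathbb F$ with $|\Lambda|=D+1$. The polynomial is nonzero at some point of $\Lambda^6$. Therefore
$$\{\mathcal G_\sigma(\mathbf p):\ \sigma\in\mathcal P,\ \mathbf p\in\Lambda^6,\ \Theta(q)\neq0\text{ at }\mathbf p\}$$
is a hitting set. Each of its points is computed with polynomially many field operations. ∎

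In characteristic zero, the nodes and the grid can be taken to be small integers. The points are then rational, with polynomial bit length.

**Corollary 4.8.** *Over every field, each of the following has an explicit hitting set of polynomial size:*

1. *commutative ROABPs, and in particular sums of products of univariates;*
2. *sums of powers of sums of univariates, where the size parameter includes the degrees;*
3. *tensors in $(\mathbb F^m)^{\otimes n}$ of rank at most $r$. Here the hitting set consists of $\mathrm{poly}(n,m,r)$ rank-one tensors, one of which has nonzero inner product with any given nonzero tensor in the class.*

*Proof.* Commuting layers can be reordered, which gives the first item. An $e$-th power of a sum of univariates has all cut ranks at most $e+1$ by the binomial theorem, which gives the second.

For the third, encode a tensor $\mathcal T$ as $\sum\mathcal T(i_1,\dots,i_n)\,x_1^{i_1}\cdots x_n^{i_n}$, with $0\le i_j<m$. This polynomial has all cut ranks at most $r$. Evaluating it at a point is taking an inner product with a rank-one tensor. ∎

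The third item replaces the quasi-polynomial bounds of [FS12, GKS17] for that problem by a polynomial one.

## 5 Discussion

Theorem 4.7 gives the right form of bound for any-order ROABPs, but several questions remain.

1. We do not obtain a polynomial-size hitting set for ROABPs that are narrow in only one order, even a known one. Lemma 4.2 charges for every cut, and such an ROABP can have exponentially large cut ranks away from its prefixes.
2. The third item of Corollary 4.8 covers depth-3 set-multilinear circuits whose partition is known. The case of an unknown partition, raised in [GKS17], is not covered.
3. The exponent in Theorem 4.7 is a very large constant, and we have made no attempt to reduce it.

## References

[AGKS15] M. Agrawal, R. Gurjar, A. Korwar, N. Saxena. Hitting-sets for ROABP and sum of set-multilinear circuits. *SIAM J. Comput.* 44(3), 2015.

[ASS13] M. Agrawal, C. Saha, N. Saxena. Quasi-polynomial hitting-set for set-depth-Δ formulas. *STOC* 2013.

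[BLM+26] S. Bhardwaj, F. Lakhani, P. Mukhopadhyay, R. Saptharishi, P. Shastri, A. K. Sinhababu. Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436, 2026.

[For75] G. D. Forney, Jr. Minimal bases of rational vector spaces, with applications to multivariable linear systems. *SIAM J. Control* 13(3), 1975.

[FS12] M. A. Forbes, A. Shpilka. On identity testing of tensors, low-rank recovery and compressed sensing. *STOC* 2012.

[FS13] M. A. Forbes, A. Shpilka. Quasipolynomial-time identity testing of non-commutative and read-once oblivious algebraic branching programs. *FOCS* 2013.

[FSS14] M. A. Forbes, R. Saptharishi, A. Shpilka. Hitting sets for multilinear read-once algebraic branching programs, in any order. *STOC* 2014.

[GG20] Z. Guo, R. Gurjar. Improved explicit hitting-sets for ROABPs. *APPROX/RANDOM* 2020.

[GK16] V. Guruswami, S. Kopparty. Explicit subspace designs. *Combinatorica* 36(2), 2016.

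[GKS17] R. Gurjar, A. Korwar, N. Saxena. Identity testing for constant-width, and any-order, read-once oblivious arithmetic branching programs. *Theory of Computing* 13(2), 2017.

[KST26] N. Kaplan, A. Shpilka, Y. Tal. PIT and reconstruction for sums of powers. arXiv:2611.07106, 2026.

[Nis91] N. Nisan. Lower bounds for non-commutative computation. *STOC* 1991.

[NSS95] M. Naor, L. J. Schulman, A. Srinivasan. Splitters and near-optimal derandomization. *FOCS* 1995.

[OAI26] OpenAI. One rational matrix hitting point for noncommutative formulas; Uniform matrix hitting points in every positive characteristic. Preprints, github.com/openai/math, 2026.

[RS05] R. Raz, A. Shpilka. Deterministic polynomial identity testing in non-commutative models. *Comput. Complexity* 14(1), 2005.

[SV15] A. Shpilka, I. Volkovich. Read-once polynomial identity testing. *Comput. Complexity* 24(3), 2015.
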